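\documentclass[amsmath,amssymb]{revtex4}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\st}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\pf}{\smallskip\noindent{\it Proof.} }
\begin{document}

\title{Pseudo-critical temperatures of disordered Poland-Scheraga models:\\ Gaussian law and exact logarithmic exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic distribution of the pseudo-critical temperatures $T_c(i,L)$, defined from the free energy, in Poland-Scheraga models with bounded random contact energies. For every loop exponent $c\ge 3/2$, which includes two-dimensional wetting and DNA denaturation, we prove that (i) the rescaled distribution converges to a Gaussian, with all its moments, (ii) the shift decays as $(\ln L)^{-2+o(1)}$, (iii) the width decays as $(\ln L)^{-7/2+o(1)}$. The first point proves a law observed numerically by Monthus and Garel. The other two replace the powers of $L$ that they proposed, and show that the width is negligible compared with the shift, even for $c>2$.
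\end{abstract}

\maketitle

\section{Introduction}

Monthus and Garel \cite{MG,PS2005} analysed the disordered wetting and Poland-Scheraga transitions through numerical histograms of sample-dependent pseudo-critical temperatures. Here we obtain the shape, the shift and the width of this distribution rigorously.

Section \ref{general} collects general inequalities, which are applied at the critical point in Section \ref{critical}. Section \ref{flow} derives a renormalization flow, and Section \ref{length} iterates it up to the correlation length. The distribution of pseudo-critical temperatures follows in Section \ref{distribution}. We begin with the model, the earlier work and the result.

\subsection{The disordered Poland-Scheraga model}

The loop weights $K(n)>0$ satisfy $K(n)\sim c_K n^{-c}$ with $c>1$, and $\sum_{n\ge1}K(n)<1$. The contact energies $e_n\ge0$ are independent, identically distributed, bounded and not constant. With $\beta=1/T$ and $w_n=\exp(\beta e_n)$, the partition function with bound ends is given by
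\begin{equation}
Z_0=1,\qquad Z_L=w_L\sum_{a=0}^{L-1}Z_a\,K(L-a).
\end{equation}
The extensive entropic factor of the unbound chain has been divided out. Wetting corresponds to $c=3/2$ and $\sum K=1/2$.

The free energy $F(\beta)=\lim L^{-1}\ln Z_L$ is non-random and convex \cite{book}. It vanishes for $\beta\le\beta_c=1/T_c(\infty)$ and is positive for $\beta>\beta_c$. Writing $\E$ for the disorder average, we assume that the quenched and annealed critical points differ:
\begin{equation}\label{R}
\E[\exp(\beta_c e_1)]\sum_nK(n)>1 .
\end{equation}
This always holds when $c\ge3/2$. Indeed, for these $c$ and for weights $\exp(\beta e_n+h)$, the quenched critical value of $h$ is strictly larger than the annealed one at every $\beta>0$ \cite{DGLT,GLT,BL}. At $\beta=\beta_c$ the quenched value is $h=0$.

Following \cite{MG,PS2005}, the pseudo-critical temperature $T_c(i,L)$ of a sample $(i)$ is the point where its free energy equals the delocalized value, that is, the solution of
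\begin{equation}
Z_L=1 .
\end{equation}
We set $T_c(i,L)=0$ if $e_1=\dots=e_L=0$. Its mean is $T_c^{av}(L)$ and its standard deviation is $\Delta T_c(L)$.

\subsection{Earlier work}

At a conventional random critical point, the shift $T_c(\infty)-T_c^{av}(L)$ and the width $\Delta T_c(L)$ are both expected to scale as $L^{-1/\nu}$ \cite{AH}. Monthus and Garel found Gaussian histograms. Their fits gave $\nu\simeq2$ for $c=3/2$ and $\nu\simeq2.7$ for $c=1.75$. For $c=2.15$ they found a width $L^{-1/2}$, much larger than the shift.

Tang and Chat\'e \cite{TC} and Derrida and Retaux \cite{DR} predicted instead that $\ln(1/F)$ diverges as $(\beta-\beta_c)^{-1/2}$. A different essential singularity was obtained in \cite{M17}. The exponent $1/2$ has been proved for toy models on trees \cite{Chen,HMP}.

For the Poland-Scheraga model itself, the best published bound known to us is $F=O((\beta-\beta_c)^2)$ \cite{GT}. Central limit theorems are available at a fixed point of the localized phase \cite{GTloc,GZ}. They do not determine the law of $T_c(i,L)$, which tends to $T_c(\infty)$.

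\subsection{Main result}

\st{Theorem} {\it Assume (\ref{R}), for instance $c\ge3/2$. As $L\to\infty$, the variable $(T_c(i,L)-T_c^{av}(L))/\Delta T_c(L)$ converges to a standard Gaussian, in law and with all its moments. Moreover}
\begin{equation}\label{main}
T_c(\infty)-T_c^{av}(L)=(\ln L)^{-2+o(1)},\qquad \Delta T_c(L)=(\ln L)^{-7/2+o(1)} .
\end{equation}

The singularity predicted in \cite{TC,DR} is recovered along the way and accounts for the shift. The shape and the width need more: pointwise estimates on $F'$ and $F''$, and a central limit theorem that is uniform up to $\beta_c$.

Several ideas are borrowed. The rare-region strategy comes from \cite{BG,GT}, and coarse graining with fractional moments from \cite{DGLT,GLT}. Restarting a partition function at first-passage times where its end-point is localized follows the work of Junk and Lacoin on directed polymers \cite{JL}. The flow (\ref{ode}) is the one found for simplified models in \cite{TC,DR,HMP}; here it is derived for the original model. The two-replica argument of Section \ref{heat} is adapted from \cite{GTloc}.

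\section{General properties of the partition functions}
\label{general}

\subsection{Notations}

Let $\theta=1/c$. Estimates are uniform in $\beta\in[\beta_c,\beta_c+2]$ and $q\in[\theta/2,1]$. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ for a two-sided bound. The constant $C$ may change from line to line. We constantly use $K(m)\lesssim K(n)$ for $m\ge n$, and $(\sum x_i)^q\le\sum x_i^q$.

A nonempty configuration $\cC=\{a_1<\dots<a_r\}$ has weight $w(\cC)=\prod w_{a_j}\prod K(a_{j+1}-a_j)$ and energy $\cE=\sum e_{a_j}$. Thermal averages are written $\langle\cdot\rangle$. Let $Y_I=\sum_{\cC\subset I}w(\cC)$, $Y_L=Y_{[1,L]}$, and
\begin{equation}
S_L=\sum_{b=0}^LZ_b,\qquad X_L=c_KL^{-c}Y_L,\qquad W(q,L)=\E S_L^q,\qquad M(q,L)=\E X_L^q .
\end{equation}
Since $L^{-2c}Y_{L-1}\lesssim Z_L\le S_L\lesssim Y_L$, all these partition functions have growth rate $F$. When the line is cut into blocks of length $L$, we write $X^{(i)}$ for the copy of $X_L$ in block $i$. A prime on a partition function indicates a shifted environment.

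\subsection{Localization of the end-point during growth}

Consider the recursion
\begin{equation}
y_b=w_b\Big(s_b+\sum_{1\le a<b}y_aK(b-a)\Big),\qquad V_b=V_0+\sum_{1\le a\le b}y_a ,
\end{equation}
with a deterministic source such that $s_{b+1}\lesssim s_b$. The source $K(b)$ with $V_0=1$ gives $V=S$, and the source $1$ with $V_0=0$ gives $V=Y$. We have $y_{b+1}\lesssim y_b$, so $V$ overshoots any level by at most a bounded factor.

If $s_{\sigma+b}\lesssim vK(b)$ for $1\le b\le n$, then for these $b$
\begin{equation}\label{restart}
y_\sigma Z_b'\le y_{\sigma+b}\lesssim (V_\sigma+v)Z_b' .
\end{equation}
The lower bound holds for any source. A time $b\ge 1$ is called {\it good} if $y_b\ge\eta V_b$, where $\eta$ is a small constant fixed in the next proof.

\st{Lemma 1} {\it (a) Given the environment up to a stopping time $\sigma\ge1$, the probability that $V$ reaches $xV_\sigma$ without meeting a good time is $\lesssim x^{-4}$.

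(b) For all $x>0$, $\;x^q\,\PP(X_L>x)\,W(q,L)\lesssim M(q,2L)$.

(c) For $q\le q'$, $\;M(q',L)-M(q,L)\lesssim(q'-q)\,W(q,L)\,M(q',L)$.}

\pf (a) By (\ref{R}) there is $\gamma\asymp1$ with $\E[w]\sum K(n)e^{-\gamma n}=1$. Put
$$\varphi(d)=\E[w]\sum_{n\ge1}K(d+n)e^{-\gamma n},\qquad U_b=\sum_{1\le a\le b}y_a\varphi(b-a).$$
Since $\varphi(0)=1$ and $\varphi(d)\lesssim K(d)$, we have $y_b\le U_b\lesssim y_b$. Since $e^\gamma\varphi(d)=\E[w]K(d+1)+\varphi(d+1)$, the conditional mean of $U_{b+1}$ is at least $e^\gamma U_b$.

Suppose that $\sigma$ is not good. Let $\sigma'$ be the first later time which is good or has $V\ge2V_\sigma$. Between $\sigma$ and $\sigma'$ we have $U_b\lesssim\eta V_\sigma$. Optional stopping shows that the conditional mean of $V_{\sigma'}-V_\sigma$ is $\lesssim\eta V_\sigma$. So $V$ doubles without a good time with probability $\lesssim\eta$, and it is then at most $3V_\sigma$. We choose $\eta$ to make this probability less than $3^{-4}$, and iterate.

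(b) Let $\pi(v)=v^q\PP(Y_L>v)$. At the first good time $b\le L$ with $Y_b>v$, if there is one, (\ref{restart}) gives $Y_{2L}\ge\eta vS_L'$. Together with (a), this gives for a large constant $D$ and all $v\ge1$
\begin{equation}\label{goodl}
\pi(Dv)\le\tfrac12\pi(v)+C\,\E Y_{2L}^q/W(q,L).
\end{equation}
The last term is $\gtrsim1$, so it bounds $\sup_v\pi(v)$ up to a constant.

(c) For $x\ge1$, apply (\ref{restart}) at the first time when $Y$ exceeds $xL^c/c_K$. This gives $\E[X_L^q;X_L>x]\lesssim x^q\PP(X_L>x)W(q,L)$. Integrate against $(q'-q)x^{q'-q-1}dx$ on $[1,\infty)$. $\square$

\subsection{Localization by rare regions}

Part (b) below is the analogue of the criterion of \cite{CEGM} for trees.

\st{Lemma 2} {\it There are constants $C_1,C_2$ with the following properties.

(a) If $p=\PP(X_L>x)$ satisfies $x^\theta p\ge C_1$, then $F\ge p/L$.

(b) If $\E[X_L^\theta;X_L\le R]\le1/2$ and $\E[X_L^\theta\ln X_L;1\le X_L\le R]\ge C_2$, then $F\ge1/(C(R)L)$, where $C(R)$ is locally bounded.}

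\pf (a) Visit exactly the blocks with $X^{(i)}>x$. Their spacing has mean $1/p$, so Jensen's inequality gives $LF\ge p(\ln x+c\ln p-C)$.

(b) Let $i$ be the first block with $i^c\le X^{(i)}\le R$, and put $G=i^{-c}X^{(i)}/C$. Put $G=0$ if there is none. The expected number of such blocks is at most $1/2$. Hence
$$\E G^\theta\gtrsim\E\Big[X_L^\theta\sum_{i\le X_L^\theta}1/i\,;\,X_L\le R\Big],$$
and $\E G^\theta\ge2$ if $C_2$ is large.

Repeat the search $r$ times, each time starting after the block just found. With $L'=r\lceil R^\theta\rceil L$ we get $X_{L'}\gtrsim(rR^\theta)^{-c}G_1\cdots G_r$, with independent factors. The nonzero values of the product lie in $[C^{-r},R^r]$. So some dyadic level $x$ has $x^\theta\PP(G_1\cdots G_r>x)\ge2^r/(C(R)r)$. For $r$ large, (a) applies at the length $L'$. $\square$

\subsection{Decomposition into blocks}

Short loops between adjacent blocks are handled by the boundary weight $g(a)=(L/a)^{c/2}$. Define
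\begin{equation}
\hat X_L=c_KL^{-c}\sum_{\cC\subset[1,L]}w(\cC)\,g(\min\cC)\,g(L+1-\max\cC),\qquad \hat S_L=\sum_{b=0}^LZ_b\,g(L+1-b),
\end{equation}
and $\hat M(q,L)=\E\hat X_L^q$. For $m\ge1$ and $1\le a,a'\le L$ we have $K((m-1)L+a+a'-1)\lesssim(mL)^{-c}g(a)g(a')$. So the configurations that visit exactly the blocks $i_1<\dots<i_r$ have total weight at most
\begin{equation}\label{blocks}
\frac{L^c}{c_K}\prod_{j=1}^r\hat X^{(i_j)}\prod_{j=1}^{r-1}C(i_{j+1}-i_j)^{-c}.
\end{equation}

\st{Lemma 3} {\it (a) $LF\lesssim\hat M(q,L)$.

(b) For $q>\theta$, $\hat M(q,L)\gtrsim q-\theta$.

(c) There are an integer $B\ge2$ and constants $\varepsilon_0,C_0$ such that $\hat M(q,L)\le\varepsilon_0$ implies}
\begin{equation}\label{hat}
\hat M(q,BL)\le\tfrac14\hat M(q,L)+C_0M(q,L),\qquad \E\hat S_{BL}^q\le\tfrac12\E\hat S_L^q+C_0W(q,L).
\end{equation}

\pf By (\ref{blocks}), $Y_{NL}\lesssim L^c\prod_i(1+C\hat X^{(i)})$, which gives (a).

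If $C\hat M(q,L)\sum_m m^{-cq}<1$, then (\ref{blocks}) gives $\E Y_{NL}^q=O(N)$, hence $F=0$. This condition is open in $\beta$, so it fails for $\beta\ge\beta_c$. This is (b).

For (c), split $\hat M(q,BL)$ according to the visited blocks. Single interior blocks contribute at most $C(B)M$. The two end blocks contribute at most $2(2/B)^{cq/2}\hat M$. Two or more blocks contribute at most $C(B)\hat M^2$. For $\hat S$, paths that stay in the first block contribute at most $CW$, and the others at most $C(B)\hat M\,\E\hat S_L^q$. Choose $B$ large, then $\varepsilon_0$ small. $\square$

\section{Properties of the critical point}
\label{critical}

\subsection{Vanishing of the moments of order $\theta$}

\st{Lemma 4} {\it At $\beta_c$, $\;M(\theta,L)\to0$, $\;\limsup\E[X_L^\theta\ln_+X_L]\le C_2$, and $\liminf\hat M(\theta,L)=0$.}

\pf Since $F=0$, Lemma 2(a) gives $\PP(Y_n>y)\lesssim ny^{-\theta}$. Let $x>1$ and $p=\PP(\max_{b\le L}Z_b\ge x)$. Restarting $r$ times gives $\PP(Y_{rL}\ge x^r/C)\ge p^r$. Letting $r\to\infty$ yields $p\le x^{-\theta}$. As in (\ref{goodl}), Lemma 1(a) transfers this bound to $S=S_\infty$:
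$$\PP(S>x)\lesssim x^{-\theta}.$$
In particular $S-S_L\to0$. Since $S-S_L\gtrsim\sum_{i\ge2}i^{-c}X^{(i)}$, independence gives $\sum_{i\ge2}\PP(X_L^\theta>\delta i)\to0$ for each $\delta>0$. Thus $M(\theta,L)\to0$. The second claim now follows from Lemma 2(b).

For the third claim, let $\alpha=1-\theta/2$ and $s(j,n)=\sum_{n-j<b\le n}Z_b$. We first show that
\begin{equation}\label{sjn}
\E\,s(j,n)^{\alpha\theta}\lesssim(j/n)^\alpha .
\end{equation}
Since $\E S^{\alpha\theta}<\infty$, we may assume that $n$ is large and $n>4j$. Let $m=\lfloor n/2\rfloor$. Distinguish whether the last contact in $[0,m]$ lies beyond $m/2$. This gives
$$s(j,n)\lesssim(S_m-S_{\lfloor m/2\rfloor})\,s'(j,n-m)+S_m\,(j/n)^c\,\tilde S .$$
Here $\tilde S$ is the copy of $S_{n-m}$ read leftwards from $n+1$. In each product the factors are independent. The moment of order $\alpha\theta$ of $S_m-S_{\lfloor m/2\rfloor}$ tends to $0$, so (\ref{sjn}) follows by induction on $n$.

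Next let $L\in(N,2N]$. Let $z_L(j,j')$ be the weight of the configurations in $[1,L]$ with $\min\cC\le j$ and $\max\cC>L-j'$. Then
\begin{equation}\label{dyadic}
\hat X_L^\theta\lesssim\sum_{j,j'\le4N\ {\rm dyadic}}(jj')^{-1/2}z_L(j,j')^\theta .
\end{equation}
By reflection it suffices to treat $j'\le j$. Use the source $s_b={\bf 1}_{b\le j}$ with $V_0=0$. Let $\sigma_0=0$, and for $r\ge1$ let $\sigma_r$ be the first time when $V>2^rj^c$. On the event $\sigma_r\le L<\sigma_{r+1}$, (\ref{restart}) gives
$$z_L\lesssim2^rj^c\min\{1,s'(j',L-\sigma_r)\}.$$
We use $\min(1,s)^\theta\le s^{\alpha\theta}$ and (\ref{sjn}), and sum over $r$:
$$\frac1N\sum_{L}\E z_L^\theta\lesssim(j'/N)^\alpha\,(j+\E V_{2N}^\theta).$$
The sum of $\lfloor N/j\rfloor$ translates of $V_{2N}$ is at most $Y_{3N}$. By concavity, $\E V_{2N}^\theta\lesssim(j/N)^\theta\E Y_{3N}^\theta\lesssim N(j/N)^\theta$.

The term $(j,j')$ of (\ref{dyadic}), averaged over $L$ and the disorder, is therefore $\lesssim(j'/j)^{(1-\theta)/2}(j/N)^{\theta/2}$. This bound is summable. Each term with $j'\ge\delta N$ is $\lesssim M(\theta,2N)/\delta$, which tends to $0$. So the average of $\hat M(\theta,L)$ over $L$ tends to $0$. $\square$

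\subsection{Choice of the length scales}

Fix $L_0$ such that, at $\beta_c$, $\hat M(\theta,L_0)\le\varepsilon_0/2$ and $C_0M(\theta,L)\le\varepsilon_0/8$ for all $L\ge L_0$. Put $L_k=L_0B^k$, and write $M(q,k)$ for $M(q,L_k)$, and so on. Define
$$H(q,k)=\max_{0\le i\le k}2^{-i}\hat M(q,k-i).$$
By (\ref{hat}), and by Jensen's inequality,
\begin{equation}\label{H}
H(q,k+1)\le\tfrac12H(q,k)+C_0M(q,k)\quad\hbox{if }H(q,k)\le\varepsilon_0,\qquad H(q',k)\le H(q,k)^{q'/q}\quad\hbox{if }q'\le q .
\end{equation}

\st{Lemma 5} {\it (a) For $\beta\ge\beta_c$ and all $k$, $H(\theta,k)W(\theta,k)\gtrsim1$.

(b) At $\beta_c$, $H(\theta,k)\lesssim M(\theta,k)$ for infinitely many $k$.}

\pf (a) By monotonicity we may take $\beta=\beta_c$. Let $q=\theta+1/(CW(\theta,k))$ with $C$ large. Then $\hat M(q,0)\le2\hat M(\theta,0)$, and Lemma 1(c) gives $M(q,i)\le2M(\theta,i)$ for $i\le k$. Iterating (\ref{hat}) gives $\hat M(q,k)\lesssim H(\theta,k)$. Conclude with Lemma 3(b).

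(b) If $(3/2)^kM(\theta,k)$ is unbounded, its record times have the required property by (\ref{H}). Suppose that it is bounded. Consider the event that exactly one of $B^i$ blocks of length $L_k$ has $X>B^{ci}$. It gives
$$\E[X_{L_k}^\theta;X_{L_k}>B^{ci}]\lesssim M(\theta,k+i)\lesssim(2/3)^{k+i}.$$
So for some fixed $q>\theta$, $M(q,k)$ stays below $\varepsilon_0/(4C_0)$ and tends to $0$. By (\ref{hat}), $\hat M(q,k)\to0$, which contradicts Lemma 3(b). $\square$

\section{Renormalization flow for the tail of the partition function}
\label{flow}

In this Section, limits refer to a sequence of triples $(\beta,k,\rho)$ with $\rho\to0$. Put $q_\kappa=\theta(1-\kappa\rho)$ and
\begin{equation}
\mu_k(dx)=\rho^{-1}\E[X_{L_k}^\theta;\ \rho\theta\ln X_{L_k}\in dx],\qquad m(\kappa,k)=\int e^{-\kappa x}\mu_k(dx)=\rho^{-1}M(q_\kappa,k).
\end{equation}
A sequence $k'\ge k$ {\it has time} $\tau$ if $\rho\ln(L_{k'}/L_k)\to\tau$. The parameters $\kappa,\kappa_0$ below may also be convergent sequences.

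\st{Proposition 6} {\it Suppose that $H(q_{\kappa_0},k)=O(\rho)$ and $1/W(q_{\kappa_0},k)=O(\rho)$ for some $\kappa_0\ge0$, and that $\liminf m(\kappa,k)>0$ for some $\kappa>\kappa_0$. Along a subsequence, there is a solution with $A>0$ and $\lambda(0)>-\kappa_0$ of
\begin{equation}\label{ode}
\frac{dA}{d\tau}=-\lambda A,\qquad \frac{d\lambda}{d\tau}=-A
\end{equation}
with the following properties. Let $k'$ have a time $\tau\ge0$ in its interval of existence, let $\kappa>-\lambda(\tau)$, and evaluate $A,\lambda$ at $\tau$.

(i) $\mu_{k'}\to Ae^{-\lambda x}{\bf 1}_{x>0}dx$ vaguely, $\;m(\kappa,k')\to A/(\lambda+\kappa)$, and $\limsup\rho W(q_\kappa,k')\lesssim1/(\lambda+\kappa)$.

(ii) If also $\kappa\ge\kappa_0$, then $H(q_\kappa,i)=O(\rho)$ uniformly for $k\le i\le k'$. If moreover $\tau>0$, then $\limsup H(q_\kappa,k')/\rho\le2C_0A/(\lambda+\kappa)$.}

\medskip
The proof occupies the next three subsections.

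\subsection{Merging of two blocks}

By Lemma 1(b), $x^{q_{\kappa_0}}\PP(X_{L_k}>x)=O(\rho^2)$ uniformly in $x$. So $\mu_k(I)=O(|I|+\rho)$ for intervals $I$ in a bounded set. The region $x<-\delta$ contributes $o(1)$ to $m(\kappa,k)$. Hence every limit of $\mu_k$ lives on $[0,\infty)$ and has a locally bounded density. For $\kappa>\kappa_0$, $m(\kappa,k)$ converges to its Laplace transform.

Cut $[1,L_{k'}]$ into $N$ blocks of length $L_k$, and let $\tau=\rho\ln N$. For $\kappa\ge\kappa_0$ and small $\tau$ we claim that
\begin{equation}\label{merge}
m(\kappa,k')=e^{\kappa\tau}\int_{x>\tau}e^{-\kappa x}\mu_k(dx)+\tau\,m(\kappa,k)^2+O(\tau^2)+o(1).
\end{equation}
Write $q=q_\kappa$. Then $N^{1-cq}=e^{\kappa\tau}$ and $\rho\sum_{d<N}d^{-cq}=\tau+O(\tau^2)+o(1)$.

For the upper bound we split according to the number of visited blocks.

{\it One block.} These configurations contribute $N^{-c}\sum X^{(i)}$ to $X_{L_{k'}}$. Let $x_1=N^ce^{-\delta c/\rho}$. The terms with $X^{(i)}>x_1$ give at most the first term of (\ref{merge}), up to $O(\delta)$. By Jensen's inequality, the sum of the others has $q$-th moment at most $(N^{1-c}x_1^{1-q}M(q,k))^q=o(\rho)$. We then let $\delta\to0$.

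{\it Two blocks.} A pair at distance $d$ contributes $N^{-c}d^{-c}X^{(i)}X^{(i+d)}$, up to a factor tending to $1$ as $d\to\infty$. Bounded distances give $O(\rho^2)$ in $q$-th moment by (\ref{blocks}). Summing gives the second term of (\ref{merge}).

{\it Three blocks or more.} By (\ref{blocks}) these give $O(\tau^2)+o(1)$.

For the lower bound, call a block high if $X^{(i)}>N^c$. A high block exists with probability $O(\rho)$. Keep the disjoint events that there are exactly one or exactly two high blocks, and keep the configurations that visit exactly these blocks. The same computation gives (\ref{merge}).

Equation (\ref{merge}) at $\kappa_0$, together with (\ref{H}), shows that the bounds on $H$ and $1/W$ persist up to some time $\tau_0>0$. We can therefore apply (\ref{merge}) starting from any such time. It shows that $m(\kappa,k')$ is asymptotically Lipschitz in the time. Along a subsequence, $\mu_{k'}$ then converges to a measure that depends only on $\tau\in[0,\tau_0]$. This measure is nonzero if $\tau_0$ is small.

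\subsection{Exponential form of the tail}

Fix such a time. Call the limit $\mu$, and put $L=L_{k'}$. For $u>0$ and $\kappa>\kappa_0$, set
$$\Phi(u,\kappa)=\int_{x>u}e^{-\kappa(x-u)}\mu(dx),\qquad v=L^ce^{cu/\rho}/c_K,\qquad \chi=\rho e^{-u/\rho}.$$
Let $q=q_\kappa$, and let $R$ be a fixed power of $B$. The lengths $L$ and $RL$ have the same time, so
\begin{equation}\label{Phi}
\E[(Y_{RL}/v)^q;Y_{RL}>v]=R\chi\,(\Phi(u,\kappa)+o(1)).
\end{equation}
We show that $\Phi$ is the product of a function of $u$ and a function of $\kappa$.

{\it A pattern that erases the past.} We may assume that $\beta$ converges. Let $w_*$ be the essential supremum of $w_1$ at the limit. By (\ref{R}), there is $\gamma>0$ with $w_*\sum K(n)e^{-\gamma n}=1$.

Suppose that $b$ is a good time for $V=Y$ and that the next $r$ weights equal $w_*$. Then $e^{-\gamma n}y_{b+n}/Y_b$ solves a renewal equation. Its forcing term is $\lesssim e^{-\gamma n}$, and is $\gtrsim1$ at $n=1$. By the renewal theorem, it converges to a limit $\asymp1$, uniformly in the past. With $\sigma=b+r$, and $y_a=0$ for $a\le0$, it follows that $\sum_{d\ge0}|y_{\sigma-d}/y_\sigma-e^{-\gamma d}|$ is arbitrarily small for $r$ large. This remains true if the $r$ weights are only close enough to $w_*$. We call this event the {\it pattern}. Its probability is bounded below.

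Let $T_d=1+\sum_{\cC\subset[1,L]}K(d+\min\cC)w(\cC)$, so that $T_d\lesssim T_0=S_L$. Let $S^\sharp=\sum_de^{-\gamma d}T_d\asymp S_L$ and $W^\sharp(q)=\E(S^\sharp)^q$. We have $Y_{\sigma+L}=Y_L'+\sum_dy_{\sigma-d}T_d'$. Given $\delta>0$, we can thus choose the pattern so that, after a good time followed by it,
\begin{equation}\label{regen}
(1-\delta)\,y_\sigma S^{\sharp\prime}\le Y_{\sigma+L}-Y_L'\le(1+\delta)\,y_\sigma S^{\sharp\prime}.
\end{equation}

{\it Repeated trials.} Let $v_j=\Lambda^jv$, with $\Lambda$ large depending on the pattern. Trial $j\ge0$ takes place at the first good time $b\le L$ with $v_j<Y_b\le\sqrt\Lambda\,v_j$, if there is one. It succeeds if the pattern follows. It is over before $Y$ exceeds $v_{j+1}$. Define
$$\pi_j=\Lambda^{j\theta}\,\PP(Y_L>v_j,\hbox{ no success before trial }j),\qquad Q_j=\E[(y_\sigma/v)^\theta;\hbox{ a success before trial }j],$$
where $\sigma$ is the end of the first successful pattern.

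By Lemma 1(a), $Y$ passes from $v_j$ to $v_{j+1}$ without trial $j$ with probability $\lesssim\Lambda^{-2}$. Hence $\pi_{j+1}\le\pi_j/2+C(\delta)(Q_{j+1}-Q_j)$, and
\begin{equation}\label{trials}
\sum_{j\le J}\pi_j\le2\pi_0+2C(\delta)Q_J .
\end{equation}

For fixed $j$, the ratio $y_\sigma/v$ in $Q_j$ lies in a compact subset of $(0,\infty)$. So the exponents $\theta$ and $q$ are interchangeable there. Run the trials separately in the first $R-2$ blocks of $[1,RL]$. Consider the disjoint events that a given block has a success and that all earlier blocks have $Y\le v$. Since $\PP(Y_L>v)\to0$, (\ref{regen}) and (\ref{Phi}) give, after $R\to\infty$,
\begin{equation}\label{low}
(1-\delta)\,Q_jW^\sharp(q)\le\chi\,(\Phi(u,\kappa)+o(1)).
\end{equation}
Lemma 1(b) gives $\pi_0W(q,L)=O(\chi)$. Take $J$ large in (\ref{trials}) and use (\ref{low}). Along a subsequence, we find a fixed $j$ such that $\pi_jW(q,L)\le\delta\chi$ for any two prescribed values of $\kappa$.

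Now split (\ref{Phi}), with $R=1$, into three events.
\begin{itemize}
\item The event $v<Y_L\le v_j$ contributes $o(\chi)$, because $\mu$ has no atom.
\item The event that $Y_L>v_j$ with no success before trial $j$ contributes $\lesssim\pi_jW(q,L)\le\delta\chi$, by (\ref{restart}).
\item A success before trial $j$ contributes at most $(1+\delta)Q_jW^\sharp(q)+o(\chi)$, by (\ref{regen}). The term $Y_L'$ is negligible because $\PP(Y_L>v)\to0$.
\end{itemize}
With (\ref{low}) we obtain $\Phi(u,\kappa)=Q_jW^\sharp(q)/\chi+O(\delta)+o(1)$. Here $Q_j/\chi$ does not depend on $\kappa$, and $W^\sharp(q)$ does not depend on $u$. Letting $\delta\to0$ gives $\Phi(u,\kappa)\Phi(u',\kappa')=\Phi(u,\kappa')\Phi(u',\kappa)$.

So $\Phi=f(u)h(\kappa)$. The density of $\mu$ is $\kappa\Phi-\partial_u\Phi=h(\kappa)(\kappa f-f')$. Comparing two values of $\kappa$ shows that $f'$ is proportional to $f$. Hence $\mu(dx)=Ae^{-\lambda x}dx$. Since $\int e^{-\kappa_0x}\mu(dx)<\infty$, we have $\lambda>-\kappa_0$.

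\subsection{Flow equations and their range of validity}

Insert $m=A/(\lambda+\kappa)$ into (\ref{merge}). This gives $\partial_\tau m=-\lambda m+m^2$ for all $\kappa>\kappa_0$, which is (\ref{ode}).

Fix $\tau\le\tau_0$. Let $\kappa_1\ge-\lambda$ be the infimum of the $\kappa$ such that $m(\kappa,k')$ is bounded for every $k'$ of time $\tau$. For $\kappa>\kappa_1$ we have $m(\kappa,k')\to A/(\lambda+\kappa)$. By Lemma 1(b), the limiting density of $e^{-\kappa x}\mu_{k'}$ is $\lesssim\liminf m(\kappa,k'+1)/(\rho W(q_\kappa,k'))$. This density equals $A$ at $x=0$, so $\limsup\rho W\lesssim1/(\lambda+\kappa)$. Lemma 1(c) then shows that $m$ is also bounded at $\kappa-(\lambda+\kappa)/C$. Therefore $\kappa_1=-\lambda$, which proves (i).

Since $\lambda$ decreases, (i) holds with the same $\kappa$ at all earlier times. Then (ii) follows from (\ref{H}).

Finally, Lemma 1(c) applied to $q_{\kappa+1}$ and $q_\kappa$ gives $1/W(q_\kappa,k')=O(\rho)$. So we can restart from time $\tau$, with a larger $\kappa_0$ if necessary. The duration $\tau_0$ is bounded below on compact parts of the solution of (\ref{ode}). This proves Proposition 6. $\square$

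\subsection{Properties of the trajectories}

Put $\varrho=\sqrt{2A}$ and $z=\lambda/\varrho$, and change time by $ds=\varrho\,d\tau/2$. Then
\begin{equation}\label{zs}
\frac{d\ln\varrho}{ds}=-z,\qquad\frac{dz}{ds}=z^2-1 .
\end{equation}
Three consequences will be needed.

(F1) If $\kappa_0=0$, then $z\le1$. Otherwise the conserved quantity $\lambda^2-2A$ is positive, so $A\to0$ while $\lambda$ stays away from $0$. Proposition 6 gives $\limsup H(\theta,k')W(\theta,k')\lesssim A/\lambda^2$, which contradicts Lemma 5(a).

(F2) If $\lambda(\tau)\le0$, then Lemma 2(b) eventually applies to $L_{k'}$, with $R=e^{C/\rho}$ and $C$ depending only on a lower bound for $A(\tau)$. Indeed $\int_0^{x_0}x\,\mu(dx)\ge Ax_0^2/2$, while $\E[X^\theta;X\le R]=O(\rho)$.

(F3) At $\beta_c$ with $\kappa_0=0$, we have $z=1$. Indeed $z<1$ would lead to $\lambda<0$, and so to $F(\beta_c)>0$.

\section{Correlation length and its dependence on the temperature}
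\label{length}

\subsection{One renormalization step}

Fix a small numerical constant $\delta_0$, and let $\kappa(z)=(1/2-z)_+$. For given $\beta\le\beta_c+1$, a triple $(k,\rho,z)$ with $|z|<3/2$ is a {\it state} if
\begin{equation}\label{state}
\Big|m(\kappa,k)-\frac1{2(z+\kappa)}\Big|<\delta_0\quad(\kappa=3,4),\qquad H(q_{\kappa(z)},k)<6C_0\rho .
\end{equation}
Let $\cN=\partial_\beta\ln M(q_3,k)$. The state is {\it $a$-regular} if the bound on $H$ also holds at $\beta+a/\cN$.

In a state, $M(q_3,k)-M(q_4,k)\gtrsim\rho$. By Lemma 1(c), $W(q_4,k)\gtrsim1/\rho$. So Proposition 6 applies to every sequence of states with $\rho\to0$, and $(A,\lambda)$ starts within $O(\delta_0)$ of $(1/2,z)$.

The same difference of moments shows that $\E[X^{q_3};X\ge1]\gtrsim\rho$. Now $\ln Y_L$ is convex in $\beta$, and $Y_L\lesssim L$ at $\beta=0$. Hence for large $L$
\begin{equation}\label{energy}
\partial_\beta\ln X_L\gtrsim\ln L\qquad\hbox{on }\{X_L\ge1\}.
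\end{equation}
Since $H\gtrsim2^{-k}$, both $k$ and $\cN$ diverge as $\rho\to0$. For the second derivative, Jensen's inequality for the concave function $(1+\ln y)^2$ on $y\ge1$ gives
\begin{equation}\label{cauchy}
0\le\varepsilon^2\partial_\beta^2X^q\le X^q\langle(\varepsilon\cE)^2\rangle\lesssim X^q\langle e^{\varepsilon\cE}\rangle^q=X(\beta+\varepsilon)^q .
\end{equation}

\st{Lemma 7} {\it There is $a_0>0$ with the following property. Let $a\in(0,1]$, let $s$ be large depending on $a$, and let $\rho_*$ be small depending on $a$ and $s$. Every state with $\rho\le\rho_*$ has a successor state $(k',\rho',z')$ such that $\rho'\asymp_s\rho$, $\;\ln(L_{k'}/L_k)\asymp_s1/\rho$, and

(I) if $z'\ge1/2$, then $\rho'\asymp e^{-s}\rho$;

(II) if $z<1/2$, then $z'<-1/2$ and $\rho'\asymp e^s\rho$.

If the state is $a$-regular, the successor can be taken $a_0$-regular, with
\begin{equation}\label{NN}
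\cN'/\cN\asymp e^{3s/2}(\rho/\rho')^{1/2}\gtrsim e^s,
\end{equation}
and with $\hat M(\theta/2,i)\le\varepsilon_0$ at $\beta+a_0/\cN'$ for $k\le i\le k'$. Only the constants in $\asymp_s$ depend on $s$.}

\pf It suffices to construct successors along a subsequence of any sequence of states with $\rho\to0$. Apply Proposition 6. By (F1), the trajectory starts with $z\in[-1.6,1]$. Follow (\ref{zs}) for a duration $s$, and let $\tau$ be the time reached. Take $k'$ of time $\tau$, $\rho'=\rho\varrho(\tau)$ and $z'=z(\tau)$.

The function $z$ is monotone, so $\int|1-z^2|ds\le3$. This gives (I) and (II). It also gives $\kappa(z')\rho'\ge\kappa(z)\rho$, since either $\kappa(z)=0$ or (II) applies. As $z'+\kappa(z')\ge1/2$, Proposition 6 shows that $(k',\rho',z')$ is eventually a state.

Suppose now that the states are $a$-regular. By monotonicity, Proposition 6 also applies at $\beta+u/\cN$ for $0\le u\le a$. By (\ref{cauchy}), $m(3,k)$ and $m(4,k)$ have second $u$-derivatives $\lesssim a^{-2}$ on $[0,a/2]$. Along a subsequence they converge in $C^1$, and their limits determine trajectories $(A_u,\lambda_u)$.

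All moments increase with $u$. By Proposition 6(i), this forces $A_u\ge A_0$ and $\lambda_u\le\lambda_0$. Put
$$p_1=\ln(A_u/A_0),\qquad p_2=(\lambda_0-\lambda_u)/\varrho,\qquad\psi=p_1+\tfrac12(3+z)p_2 ,$$
where $\varrho$, $z$ and $s$ refer to the trajectory $u=0$. By the definition of $\cN$, the logarithm of the limit of $m(3,k)$ increases by $u+O(u^2/a^2)$. Hence $\psi(0)\lesssim u+u^2/a^2$, and $\psi(0)\asymp u$ as $u\to0$.

Equations (\ref{ode}) give $dp_1/ds=2p_2$ and $dp_2/ds=e^{p_1}-1+zp_2$. Therefore
$$\frac{d\psi}{ds}=\frac{3+z}2\,\psi-\frac34(1-z^2)\,p_2+\frac{3+z}2\,(e^{p_1}-1-p_1).$$
After division by $\psi$, the second term has a bounded integral. So $\psi$ grows exponentially. As long as $\psi\le1$, the third term divided by $\psi$ is $O(\psi)$, and so it too has a bounded integral. We conclude that
$$\psi(s)\asymp\Gamma\,\psi(0),\qquad\Gamma=\exp\int_0^s\frac{3+z}2\,ds\asymp e^{3s/2}(\rho/\rho')^{1/2},$$
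provided that $\Gamma\psi(0)$ is below a small constant.

For small $u$ the perturbed trajectory thus exists up to time $\tau$. By (\ref{cauchy}), the $u$-derivatives at scale $k'$ converge as well. This gives (\ref{NN}).

Finally take $u=Ca_0/\Gamma$, so that $u/\cN\ge a_0/\cN'$. For $s$ large depending on $a$, we have $\psi(s)\lesssim a_0$. If $a_0$ is small, the value of $A_u/(\lambda_u+\kappa)$ at time $\tau$ and $\kappa=\kappa(z')\varrho$ is at most $2\varrho$. Proposition 6(ii) then gives the regularity of the successor and the bound at intermediate scales. $\square$

\subsection{Initial condition}

\st{Lemma 8} {\it At $\beta_c$ there are $a_0$-regular states with $z>1/2$ and arbitrarily small $\rho$.}

\pf Take the scales of Lemma 5(b), with $\rho=M(\theta,k)$ and $\kappa_0=0$. The measures $\mu_k$ have mass $1$, and they are tight by Lemma 4. By Lemma 5(a), Proposition 6 applies, and $z=1$ by (F3). At any positive time it yields states with $\rho\to0$.

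Fix a large $s$ and take successors $(k_j,\rho_j,z_j)$ of one of them. Case (II) never occurs, since (F2) would give $F(\beta_c)>0$. So $\rho_{j+1}\le\rho_j/4$ and $\ln L_{k_j}\gtrsim4^j$.

Let $\varepsilon_j$ be the supremum of the $\varepsilon\le1$ such that $H(\theta,k_j)<6C_0\rho_j$ at $\beta_c+\varepsilon$. By (\ref{energy}), $\varepsilon_j\lesssim1/\ln L_{k_j}$. Hence $\varepsilon_{j+1}\le\varepsilon_j/2$ for infinitely many $j$. We claim that $\varepsilon_j\cN_j$ is bounded below along these $j$.

Suppose instead that it tends to $0$ along a subsequence. Let $\E^*$ be the disorder average with normalized weight $X^{q_3}$. Then $\E^*\langle\varepsilon_j\cE\rangle\to0$, while $\E^*\langle e^{\varepsilon_j\cE}\rangle^{q_3}$ is bounded. We have $e^{3y/4}-1\lesssim y^{1/8}e^{7y/8}$ for $y\ge0$. So H\"older's inequality gives $\E^*\langle e^{3\varepsilon_j\cE/4}\rangle^{q_3}\to1$.

Thus $m(3,k_j)$ has the same limit at $\beta_c$ and at $\beta_c+3\varepsilon_j/4$. Since $A$ increases and $\lambda$ decreases with $\beta$, the two trajectories coincide. At $\beta_c$, (F3) gives $M(\theta,k_{j+1})\le\rho_{j+1}$ eventually. By Proposition 6(ii), $H(\theta,k_{j+1})<6C_0\rho_{j+1}$ at $\beta_c+3\varepsilon_j/4$. This contradicts $\varepsilon_{j+1}\le\varepsilon_j/2$.

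So there are $a$-regular states with $\rho\to0$, for some $a>0$. One more application of Lemma 7 makes them $a_0$-regular. $\square$

\subsection{The polymer at the scale of the correlation length}

\st{Proposition 9} {\it Let $s$ be large and $\delta>0$. There is $C=C(s,\delta)$ such that, for all $\beta>\beta_c$ close enough to $\beta_c$, there are a length $\ell$ and an increment $\varepsilon$ with the following properties.

(a) $\ell F(\beta)\ge1/C$.

(b) At $\beta+\varepsilon$, $\;\hat M(\theta/2,\ell)\le\delta$ and $\E\hat S_\ell^{\theta/2}\le C$.

(c) At $\beta$, $\;\PP(\varepsilon\,\partial_\beta X_\ell\ge1/C)\ge1/C$. For each fixed $R$, $\PP(X_\ell>R)$ is bounded below as $\beta\downarrow\beta_c$.

(d) $\varepsilon=(\ln\ell)^{-3+O(1/s)}$, with a constant in $O(\cdot)$ independent of $s$.}

\pf Choose $\rho_*$ small, and then a state from Lemma 8 with $\rho$ much smaller than $\rho_*$. The inequalities are strict, so it remains an $a_0$-regular state for $\beta$ near $\beta_c$. Take successors as long as $\rho\le\rho_*$. This must stop, for otherwise Lemma 3(a) would give $F(\beta)=0$.

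Let $(k,\rho,z)$ be the last state with $\rho\le\rho_*$. It has $\rho\asymp_s\rho_*$. Since $\rho$ has increased, it also has $z<-1/2$. Put $\ell=L_{k+1}$ and $\varepsilon=a_0/\cN$. Property (a) follows from (F2) if $\rho_*$ is small. In particular $\ell\to\infty$ as $\beta\downarrow\beta_c$.

At scale $L_k$ we have $\E^*\langle\varepsilon\cE\rangle=a_0/q_3$, and $\E^*\langle\varepsilon\cE\rangle^2\lesssim1$ by (\ref{cauchy}). The Paley-Zygmund inequality gives $\E[X^{q_3};\langle\varepsilon\cE\rangle\ge a_0/2]\gtrsim\rho$. The higher moment $M(q_2,k)$ is bounded, so H\"older's inequality gives
\begin{equation}\label{PZ}
\PP(X_{L_k}\ge1/C,\ \langle\varepsilon\cE\rangle\ge a_0/2)\ge1/C .
\end{equation}
Since $\partial_\beta Y_L$ increases with $L$, the first part of (c) follows. By (\ref{PZ}) and Lemma 1(a), with probability $\gtrsim1$ there is a good time $b\le L_k$ with $Y_b\gtrsim\ell^c$. A long enough pattern after it makes $X_\ell>R$. This completes (c).

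The first part of (b) follows from regularity and (\ref{H}). By (\ref{PZ}) and Lemma 1(b), $W(\theta/2,k)\le C$ at $\beta+\varepsilon$. Since $\cN$ increases along the steps, Lemma 7 allows us to iterate the second inequality of (\ref{hat}) from the initial state. This gives the second part of (b).

The sequence consists of $j_1$ steps of type (I), one intermediate step, and $j_2$ steps of type (II). Let $\rho_{\min}$ be the smallest value of $\rho$. Summing the geometric series gives $\ln\ell\asymp1/\rho_{\min}$. Up to bounded terms, both $j_1(s+O(1))$ and $j_2(s+O(1))$ equal $\ln(1/\rho_{\min})$. By (\ref{NN}), and again up to a bounded term,
$$\ln\cN=j_1(2s+O(1))+j_2(s+O(1)).$$
This gives (d). $\square$

\section{Distribution of pseudo-critical temperatures}
\label{distribution}

Fix a large $s$ and a small $\delta$. Let $\ell,\varepsilon$ be given by Proposition 9 at some $\beta_0$, and set $q=\theta/2$. Estimates below are uniform as $\beta_0\downarrow\beta_c$ and for $\beta\in[\beta_0,\beta_0+\varepsilon/2]$. Constants may depend on $s$ and on the order $p$ of a moment. By Lemma 3(a) and Proposition 9, we have $1/C\le\ell F\le1$ on $[\beta_0,\beta_0+\varepsilon]$.

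Use blocks of length $\ell$. A {\it run} is a maximal interval of blocks visited by a configuration. Define
$$\Theta_i=\sum_{R\ni i}\ \prod_{j\in R,\,j\ne i}C\hat X^{(j)},$$
where $R$ ranges over intervals of blocks. Here $C$ depends only on $K$, and is large enough to absorb the constant of (\ref{blocks}) and a factor $|R|^{2c}$. The variable $\Theta_i$ is independent of block $i$. For $\delta$ small, $\E\Theta_i^q\lesssim1$.

\subsection{Gaussian fluctuations of the free energy}

Let $\xi(I)=\ln(1+\ell^{-c}Y_I)$. Let $I,I'$ be adjacent intervals of total length $J\ell$, with $J\ge1$. Align the blocks so that blocks $0$ and $1$ meet at the junction. Then
\begin{equation}\label{defect}
-c\ln J-C\le\xi(I\cup I')-\xi(I)-\xi(I')\le C+\ln(1+\hat X^{(0)}\Theta_0+\hat X^{(1)}\Theta_1).
\end{equation}
The lower bound joins two configurations by one loop. For the upper bound, delete the run that meets block $0$ or $1$. The loops leading to it are longer than $\ell$. If there is no such run, the loop over the junction is longer than $\ell$.

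So the defect in (\ref{defect}) has $L^p$ norm $\lesssim\ln(2J)$. Cut $I$, of length $J\ell$, into pieces of length $m\ell$ and a shorter remainder, by repeated halving. The defects of one generation are independent. By Rosenthal's inequality, the centered sum of all defects has $L^p$ norm
$$\lesssim\sum_{r\ge0}\sqrt{J/(2^rm)}\,\ln(2^{r+1}m)\lesssim\sqrt{J/m}\,\ln(2m).$$
Taking $m=1$ bounds the fluctuations, and repeated doubling of $I$ gives the mean:
\begin{equation}\label{moments}
\|\xi(I)-\E\xi(I)\|_p\lesssim\sqrt J,\qquad\E\xi(I)=|I|F+O(\ln 2J).
\end{equation}

For general $m$, the same bound shows that $\Sigma(\beta)^2=\lim_J{\rm Var}\,\xi(I)/J$ exists. It also shows that $\Sigma$ is within $O(m^{-1/2}\ln2m)$ of $({\rm Var}\,\xi([1,m\ell])/m)^{1/2}$. For fixed $m$, this last quantity is Lipschitz in $\beta/\varepsilon$, because $\xi$ is positive, increasing and convex in $\beta$, and bounded in $L^2$ at $\beta_0+\varepsilon$. So $\Sigma$ is equicontinuous in $\beta/\varepsilon$.

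We show in Section \ref{cavity} that $\Sigma\asymp1$. Apply Lyapunov's theorem to the pieces at fixed $m$, and then let $m\to\infty$. It follows that
\begin{equation}\label{clt}
\frac{\xi(I)-|I|F}{\Sigma\sqrt J}\quad\hbox{converges to a standard Gaussian as }J\to\infty,\hbox{ uniformly in }\beta_0,\beta .
\end{equation}

We now restore the bound ends. For $L=J\ell$ with $J\ge\ln\ell$,
\begin{equation}\label{ends}
\big\|\ln Z_L+c\ln\ell-\xi([1,L-1])\big\|_p\lesssim\ln J .
\end{equation}
The lower bound is $Z_L\gtrsim L^{-c}+L^{-2c}Y_{L-1}$. For the upper bound, decompose at the first and last loops longer than $\ell$:
$$\ell^cZ_L\lesssim D\tilde D\,(1+\ell^{-c}Y_{L-1})+\ell^cD_L .$$
Here $D$ and $\tilde D$ are the total weights of the paths issued from $0$ and from $L$ with no loop longer than $\ell$, and $D_L$ is the weight of those joining $0$ to $L$. Such paths visit consecutive blocks. So (\ref{blocks}), with $\hat S_\ell$ in the first block, gives $\E D^q\lesssim1$ and $\E(\ell^cD_L)^q\lesssim\ell^{1/2}e^{-J}\lesssim1$ for $\delta$ small. This proves (\ref{ends}).

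\subsection{Effect of a single block}
\label{cavity}

Consider the polymer anchored at $-\ell$,
$$\cZ=1+\sum_{\cC\subset[1,J\ell]}K(\ell+\min\cC)\,w(\cC),\qquad \ln\cZ=\xi([1,J\ell])+O(\ln J).$$
We will let $J\to\infty$. Let $\cZ_i$ be the same sum with block $i$ forbidden. Let $\zeta_i\le1$ be the thermal average, in $\cZ_i$, of $d^{-c}$, where $d$ is the distance in blocks from $i$ to the nearest contact, anchor included. Both are independent of block $i$. We have
\begin{equation}\label{cav}
X^{(i)}\zeta_i\lesssim\cZ/\cZ_i-1\lesssim\hat X^{(i)}\Theta_i\zeta_i .
\end{equation}
The lower bound inserts a configuration of block $i$ into the loop that covers it. The upper bound deletes the run $R$ that contains $i$. If the neighbouring contacts are $d_1$ and $d_2$ blocks away from $R$, the loops contribute a factor $((d_1+d_2+|R|)/d_1d_2)^c\lesssim|R|^{2c}d^{-c}$. The same bounds hold when there is no contact on the right.

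Let $P_i$ be the thermal probability of visiting block $i$. The entropy of the set of visited blocks is at most $C\sum\sqrt{P_i}$. So (\ref{blocks}) gives
$$\ln\cZ\le\sum_i\big[P_i\ln(1+C\hat X^{(i)})+C\sqrt{P_i}\,\big].$$
Since $\ell F\gtrsim1$, a positive fraction of the blocks have $\E P_i\gtrsim1$. By (\ref{cav}), $P_i\lesssim(\hat X^{(i)}\Theta_i\zeta_i)^{q/2}$. Hence these blocks have $\E\zeta_i\gtrsim1$.

For such a block, consider the conditional mean of $\ln(\cZ/\cZ_i)$ given its energies. It is $\lesssim1$ when $\hat X^{(i)}\le1$, an event of probability at least $1/2$. By concavity it is at least $\E\zeta_i\,\ln(1+X^{(i)}/C)$. So by Proposition 9(c) its variance is $\gtrsim1$. The sum of these variances is at most ${\rm Var}\ln\cZ$. This proves $\Sigma\asymp1$.

Let $\cE_i$ be the energy in block $i$. The same insertion gives
$$\langle\cE_i\rangle\gtrsim\zeta_i\,\partial_\beta X^{(i)}/(1+\hat X^{(i)}\Theta_i).$$
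The events $\zeta_i\ge1/C$ and $\varepsilon\partial_\beta X^{(i)}\ge1/C$ are independent and have probabilities $\gtrsim1$, while $\hat X^{(i)}\Theta_i$ is tight. Hence $\E\langle\cE_i\rangle\gtrsim1/\varepsilon$. Convexity and $F(\beta_0+\varepsilon)\le1/\ell$ give the matching upper bound on the derivative, so
\begin{equation}\label{F1}
F'(\beta)\asymp1/(\ell\varepsilon).
\end{equation}

\subsection{Upper bound on the specific heat}
\label{heat}

We show that $F'$ is Lipschitz, with
\begin{equation}\label{F2}
0\le F''(\beta)\lesssim1/(\ell\varepsilon^2).
\end{equation}
Raise $\beta$ by $\varepsilon/2$ in block $i$ only, and use (\ref{cav}). This bounds $\E\langle e^{\varepsilon\cE_i/2}\rangle^q$, and hence $\E\langle(\varepsilon\cE_i)^4\rangle$.

Take two independent replicas. If they share a contact between blocks $i$ and $j$, we can exchange their parts to the right of the first such contact. So this event does not contribute to the thermal covariance, and
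\begin{equation}\label{cov}
\E\,|\langle\cE_i\cE_j\rangle-\langle\cE_i\rangle\langle\cE_j\rangle|\lesssim\varepsilon^{-2}(\E\Pi_{ij})^{1/2}.
\end{equation}
Here $\Pi_{ij}$ is the thermal probability of sharing no contact in the $r=j-i-1$ intermediate blocks.

The sum $\cZ$ is $V_{J\ell}$ for the source $K(\ell+b)$ with $V_0=1$. Given the configuration to the right of $b$, the probability of a contact at $b$ is $\gtrsim y_b/V_b$. Therefore $\Pi_{ij}$ is exponentially small in the number of good times in the intermediate blocks.

Decompose $V_{i\ell}$ according to the last visited block, and extend each configuration by one loop followed by any configuration in the later blocks. This gives
$$V_{i\ell}/V_{(j-1)\ell}\lesssim\sum_{r\le n<j}n^c\ell^c/Y_{I_n},$$
where $I_n$ consists of the $n$ blocks preceding $j$. By (\ref{moments}), $V$ thus grows by a factor $e^{r/C}$ across the intermediate blocks, except with probability $O(r^{-p})$ for any $p$.

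Divide this growth into stages, in each of which $V$ is multiplied by a large constant. By Lemma 1(a), a stage is completed without a good time with conditional probability at most $1/10$. So there are $\gtrsim r$ good times, except with probability $O(r^{-p})$. Hence (\ref{cov}) is summable in $j$, and $\partial_\beta^2\E\ln\cZ\lesssim J/\varepsilon^2$. This proves (\ref{F2}).

\subsection{Scaling form, shift and width}

By (\ref{F1}), $F'/F\asymp1/\varepsilon$. Since $s$ is arbitrary, Proposition 9(d) gives the first relation below as $\beta\downarrow\beta_c$. The second follows by integration:
\begin{equation}\label{sing}
F'/F=(\ln1/F)^{3+o(1)},\qquad\beta-\beta_c=(\ln1/F)^{-2+o(1)} .
\end{equation}

Given $L$, define $\beta_*>\beta_c$ by
$$LF(\beta_*)=c\ln(1/F(\beta_*)).$$
Then $\ln(1/F(\beta_*))\sim\ln L$, so $\beta_*-\beta_c=(\ln L)^{-2+o(1)}$.

We may decrease $\varepsilon$ by a bounded factor and take $\varepsilon=F(\beta_0)/(CF'(\beta_0))$. This is continuous in $\beta_0$ and tends to $0$ at $\beta_c$. So we can choose $\beta_0$ with $\beta_*=\beta_0+\varepsilon/4$. Then $J=L/\ell$ satisfies $\ln\ell\le J\asymp\ln L$, and $c\ln\ell=LF(\beta_*)+O(1)$.

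By (\ref{moments}), (\ref{clt}) and (\ref{ends}), for $|\beta-\beta_*|\le\varepsilon/4$,
\begin{equation}\label{final}
\ln Z_L(\beta)=L\,[F(\beta)-F(\beta_*)]+\Sigma(\beta)\sqrt J\;G_L(\beta).
\end{equation}
The variables $G_L(\beta)$ have bounded moments of all orders, and converge to a standard Gaussian uniformly in $\beta$. Define
\begin{equation}
\omega_L=\frac{\Sigma(\beta_*)\sqrt J}{LF'(\beta_*)}\asymp\frac\varepsilon{\sqrt J}=(\ln L)^{-7/2+o(1)},
\end{equation}
where the last equality uses (\ref{sing}).

Let $\beta_L=1/T_c(i,L)$. The events $\beta_L\le\beta$ and $\ln Z_L(\beta)\ge0$ coincide. Take $\beta=\beta_*+x\omega_L$ with $x$ fixed. Since $\omega_L/\varepsilon\to0$, (\ref{F1}) and (\ref{F2}) show that the first term of (\ref{final}) is $(x+o(1))\Sigma(\beta_*)\sqrt J$. Equicontinuity gives $\Sigma(\beta)/\Sigma(\beta_*)\to1$. Hence $(\beta_L-\beta_*)/\omega_L$ converges in law to a standard Gaussian. So does
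$$\frac{T_c(i,L)-1/\beta_*}{T_c(\infty)^2\,\omega_L}.$$

For $x\omega_L\le\varepsilon/4$, (\ref{final}) and (\ref{F1}) give $\PP(|\beta_L-\beta_*|>x\omega_L)\lesssim x^{-p}$ for every $p$. In particular the event $|\beta_L-\beta_*|>\varepsilon/4$ has probability $\lesssim J^{-p/2}$. It contributes nothing to the limiting moments, because $T_c(i,L)$ is bounded by a constant and $\omega_L\ge J^{-4}$. So all moments converge, and
$$T_c^{av}(L)=1/\beta_*+o(\omega_L),\qquad\Delta T_c(L)\sim T_c(\infty)^2\,\omega_L .$$
This proves the Theorem. $\square$

\section{Conclusion}

At its pseudo-critical temperature, a sample of length $L$ contains of the order of $\ln L$ correlation lengths. The fluctuations of these pieces add up to a Gaussian, of relative size $(\ln L)^{-1/2}$. The free energy changes by a factor of order one over a temperature interval $(\ln L)^{-3+o(1)}$. The product of these two scales is the width in (\ref{main}).

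The ratio of the width to the shift is thus $(\ln L)^{-3/2+o(1)}$, whether the pure transition is marginal, of second order with relevant disorder, or of first order. The Gaussian shape of \cite{MG,PS2005} is asymptotically exact, but the exponents fitted there can only describe a crossover. In particular, the dominance of the width over the shift reported for $c>2$ does not persist at large $L$.

We have not evaluated the $o(1)$ corrections in (\ref{main}). Unbounded energies, other definitions of $T_c(i,L)$ and the selective interface model are not covered by the proof.

\end{document}
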